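\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\D}{\mathbb D}
\newcommand{\Li}{\mathcal L_{1,\infty}}

\begin{document}

\begin{frontmatter}

\title{Banach limits, traces and the Banach--Ulam problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Positive normalised traces on the weak trace class $\Li$ are parametrised by Banach limits. Each of them produces, on an arbitrary compact metric space, a measure which gives equal mass to congruent open sets. Banach and Ulam asked, in Problem~2 of the Scottish Book, whether some finitely additive measure does the same for congruent Borel sets. We show that the answer is negative, already in the plane: there is a compact set of Hausdorff dimension zero which can be cut into finitely many Borel pieces and reassembled by rigid motions into two copies of itself. No such set exists on the line. We also settle the second part of their problem. The proof rests on a causal correction theorem, which turns a bounded sequence into a coboundary for infinitely many powers of the shift at once. As an application, no trace on any operator ideal yields a non-zero congruence invariant integral on this set.
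\end{abstract}

\begin{keyword}
Banach limits \sep Singular traces \sep Invariant measures \sep Paradoxical decompositions.

\medskip \MSC Primary: 28C10 \sep 43A07 \sep 47B10 \sep 58B34
\end{keyword}

\end{frontmatter}

\section{Introduction}\label{intro}

Let $H$ be a separable Hilbert space and let $\Li$ be the ideal of compact operators $A$ on $H$ whose singular values satisfy $\mu(n,A)=O(1/n)$. Let $X$ be a compact metric space and let $\pi$ be a representation on $H$ of the algebra $\mathcal B(X)$ of bounded Borel functions on $X$. A trace $\tau$ on $\Li$ and an operator $0\le A\in\Li$ define Connes' integral
\begin{equation}\label{integral}
f\mapsto\tau(\pi(f)A),\quad f\in\mathcal B(X).
\end{equation}
One purpose of this construction is to produce a volume on spaces with no smooth structure. It recovers the Riemannian volume~\cite{C}, the geometric measure on limit sets of quasi-Fuchsian groups~\cite{CSZ}, and natural measures on many fractals and Cantor sets~\cite{GI,PB}.

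E.~Semenov, F.~Sukochev, A.~Usachev and D.~Zanin~\cite{SSUZ}, building on work of A.~Pietsch~\cite{P}, identified the positive normalised traces on $\Li$ with the Banach limits (see~\cite{PT} for an extension to other ideals). Under this identification the integral~\eqref{integral} becomes a Banach limit of a sequence of measures, one for each dyadic scale. Generalised limits of this kind are the device by which S.~Banach constructed invariant measures~\cite{Ban}.

How far can this go? Does \emph{every} compact metric space carry a volume that depends only on its metric, whether obtained from a trace or in any other way? Call two subsets of a metric space \emph{congruent} if they are isometric. The question was made precise by Banach and Ulam in 1935, as Problem~2 of the Scottish Book~\cite{SB}. It has two parts.

\begin{enumerate}
\item[(a)] Does every non-empty compact metric space carry a finitely additive probability measure on its Borel sets which takes equal values on congruent sets?
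\item[(b)] Can a compact metric space be partitioned into $n$ congruent copies of a Borel set and also into $m\neq n$ congruent copies of the same set?
\end{enumerate}

Let us recall what is known. The answer to (a) is clearly positive if some Hausdorff measure of the space is positive and finite. It is positive for countable spaces, by R.~Davies and A.~Ostaszewski~\cite{DO}, and for locally homogeneous spaces, by C.~Bandt and G.~Baraki~\cite{BB}. It is positive for subsets of the line, see~\cite{R,TW}. J.~Mycielski~\cite{M} proved that it is positive for all compact metric spaces if invariance is required only for \emph{open} sets. In the other direction, S.~Mazurkiewicz and W.~Sierpi\'nski~\cite{MS} found an unbounded paradoxical subset of the plane, and W.~Just~\cite{J} found a bounded one. These sets are countable and are not compact. To our knowledge the problem itself has remained open; see the commentary in~\cite{SB} and the book~\cite{TW}.

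We answer both parts. Our main result is the following.

\begin{thm}\label{main}
There is a non-empty compact set $X\subset\mathbb R^2$ of Hausdorff dimension zero with the following properties.

(i) There are a partition of $X$ into Borel sets $A_1,\dots,A_k$, orientation preserving rigid motions $g_1,\dots,g_k$ of the plane and an index $l$ such that
$$X=g_1A_1\sqcup\dots\sqcup g_lA_l=g_{l+1}A_{l+1}\sqcup\dots\sqcup g_kA_k.$$

(ii) Let $m\ge0$ be a finite, finitely additive measure on the algebra generated by the compact subsets of $X$. If $m$ takes equal values on congruent compact sets, then $m=0$.
\end{thm}

Part (ii) shows that the word ``open'' in Mycielski's theorem cannot be replaced by ``compact'', even if countable additivity is given up. The dimension of the ambient space is also optimal.

\begin{cor}\label{dimension}
Question (a) has a positive answer for all non-empty compact subsets of $\mathbb R^d$ if and only if $d=1$.
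\end{cor}

Thus the threshold is different from that of the Banach--Tarski paradox, which appears only in dimension three. The phenomenon in question (b) does occur.

\begin{thm}\label{partb}
There are a non-empty compact metric space $E$, a Borel set $A\subset E$ and $k\in\mathbb N$ such that $E$ can be partitioned into $k$ Borel sets congruent to $A$, and also into $2k$ Borel sets congruent to $A$.
\end{thm}

For Connes' integral this gives a sharp picture, which is stated in Theorem~\ref{traces}. On every compact metric space, every positive normalised trace yields a measure which respects congruences of open sets. On the set $X$ of Theorem~\ref{main}, no non-zero linear functional on $\mathcal B(X)$ respects all congruences.

We now explain the construction. As in~\cite{MS,J}, we use the motions $z\mapsto\lambda z+a$, where $\lambda$ is a transcendental number of modulus one and $a$ runs over a finite set. They generate a free semigroup, so a binary tree of words applied to a suitable point gives a paradoxical set. The difficulty is the closure of that set. If the closure has positive area, then Lebesgue measure answers question (a) for it. If it is null, one must still duplicate the new limit points, and this creates further limit points.

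We therefore construct a very thin compact set $Y$ which attracts, uniformly, a binary tree issuing from \emph{any} point of a large disc. We plant these trees on a congruent copy of $Y$ in general position. The resulting forest is paradoxical, it contains a copy of $Y$, and taking its closure adds only points of $Y$.

To obtain $Y$ we choose $\lambda$ extremely close to roots of unity of orders $q_1,q_2,\dots$, in the spirit of the Anosov--Katok method~\cite{AK}. An orbit stays very near a finite set provided that its partial sums along the progressions modulo $q_j$ are bounded. We need this for all $j$ simultaneously and on all branches of the tree. No bounded convolution can achieve it (Remark~\ref{linear}). The main step of the paper is a non-linear rule which does (Theorem~\ref{causal}). Its proof iterates the quadratic potential argument from D.~Blackwell's approachability theorem~\cite{Bl}, in a form that reproduces its own hypothesis.

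The paper is organised as follows.

1. Section~\ref{prel} fixes notation and recalls the results we quote.

2. In Section~\ref{corr} we prove the causal correction theorem for bounded sequences.

3. In Section~\ref{orbits} we use it to construct the rotation $\lambda$ and the attracting set $Y$.

4. In Section~\ref{set} we prove Theorems~\ref{main} and~\ref{partb} and Corollary~\ref{dimension}.

5. In Section~\ref{appl} we return to traces. Operator theory is used only there.

\section{Preliminaries}\label{prel}

We identify $\mathbb R^2$ with $\mathbb C$ and denote the closed unit disc by $\D$. Sequences are complex valued and indexed by $t\ge0$. Intervals such as $[0,N)$ consist of integers. We write $\|\cdot\|_p$ for the norm of $l_p$, and we use the real pairing
$$\langle y,f\rangle=\Re\sum_t\overline{y_t}f_t$$
whenever $f$ is finitely supported. Let $S$ be the right shift, $S(f_0,f_1,\dots)=(0,f_0,f_1,\dots)$. For $q\ge1$ set
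$$(\Sigma_qf)_t=\sum_{0\le k\le t/q}f_{t-kq}.$$
The operator $\Sigma_q$ is the inverse of $1-S^q$ on the space of all sequences, and it commutes with $S$. Hence $\Sigma_qf$ is bounded if and only if $f\in(1-S^q)l_\infty$. In that case every $S^q$-invariant functional on $l_\infty$ vanishes on $f$.

\begin{dfn}
A finitely supported sequence $f$ is called $q$-balanced if the sum of its terms over each residue class modulo $q$ is zero.
\end{dfn}

Shifts and linear combinations of $q$-balanced sequences are $q$-balanced. A $q$-balanced sequence is $q'$-balanced for every divisor $q'$ of $q$.

\begin{lem}\label{overlap}
Let $f=\sum_kf_k$, where $f_k$ is supported in a finite interval $I_k$ and $\|f_k\|_1\le\varepsilon$. Suppose that every $t$ belongs to at most $n$ of the intervals $I_k$. Then $\|f\|_\infty\le n\varepsilon$. If all $f_k$ are $q$-balanced, then also $\|\Sigma_qf\|_\infty\le n\varepsilon$.
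\end{lem}

\begin{proof}
The first assertion is clear. If $f_k$ is $q$-balanced, then $\Sigma_qf_k$ is supported in $I_k$, and its terms have modulus at most $\|f_k\|_1$.
\end{proof}

We quote two results. The first is used only for the case $d=1$ of Corollary~\ref{dimension}.

\begin{thm}[\cite{R}, see also \cite{TW}]\label{supra}
Suppose that a group $G$ acts on a set $\Omega$ and that all finitely generated subgroups of $G$ have subexponential growth. For every non-empty $X\subset\Omega$ there is a $G$-invariant finitely additive measure $m:2^\Omega\to[0,\infty]$ with $m(X)=1$.
\end{thm}

The second is used only in Section~\ref{appl}. A trace on $\Li$ is a linear functional with $\tau(AT)=\tau(TA)$ for all $A\in\Li$ and all bounded $T$. It is normalised if it takes the value $1$ on ${\rm diag}\{1/(n+1)\}_{n\ge0}$, where ${\rm diag}$ refers to a fixed orthonormal basis. A Banach limit is a positive $S$-invariant functional on $l_\infty$ which takes the value $1$ on the constant sequence $\mathbf 1$. For $x\in l_\infty$, let $Dx$ be the sequence in which the number $2^{-n}x_n\log2$ is repeated $2^n$ times, for $n=0,1,\dots$ in turn.

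\begin{thm}[{\cite[Corollary 4.2]{SSUZ}}]\label{bijection}
The map $\tau\mapsto\tau\circ{\rm diag}\circ D$ is a bijection from the set of positive normalised traces on $\Li$ onto the set of Banach limits.
\end{thm}

\section{Causal corrections of bounded sequences}\label{corr}

A map $u\mapsto v$ between sequences is called \emph{causal} if, for every $t$, the difference $v_t-u_t$ depends only on $u_0,\dots,u_{t-1}$. In other words, the correction at time $t$ is chosen before $u_t$ is revealed.

\begin{thm}\label{causal}
There are integer valued functions $N_j=N_j(q_1,\dots,q_j)$, $j\ge1$, with the following property. Let $q_1\ge2$ be any integer, and for each $j$ let $q_{j+1}$ be any positive multiple of $N_j$. Then $N_j$ is a multiple of $q_j$ with $N_j\ge2q_j$, and there is a causal map $u\mapsto v$ on the unit ball of $l_\infty$ such that
$$\|v\|_\infty\le6\quad\text{and}\quad\|\Sigma_{q_j}v\|_\infty\le65N_j\quad\text{for all } j\ge1.$$
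\end{thm}

It is essential that the bound for $\Sigma_{q_j}v$ does not depend on $q_{j+1},q_{j+2},\dots$

\begin{rem}\label{linear}
For finitely many moduli one can take $v=\prod_{i\le j}(1-S^{q_i})u$, but the bounds then grow with $j$. No convolution $v=h*u$ with $h\in l_1$ and $h_0=1$ works for all $j$. Indeed, testing on $u_t=\omega^{-t}$ shows that the continuous function $\sum_th_t\omega^t$ would vanish at all roots of unity of order dividing some $q_j$. These are dense in the circle.
\end{rem}

We build the map from finite pieces. An element of $\D^N$ is regarded as a sequence supported in $[0,N)$.

\begin{dfn}
An $N$-plan is a causal map $\Phi$ from $\D^N$ to the sequences supported in $[0,3N)$. The values of $\Phi$ are called its outcomes.

A family $\mathcal P$ of $N$-plans is complete if for every sequence $y$ there is $\Phi\in\mathcal P$ such that
$$\langle y,\Phi(u)\rangle\le0\quad\text{for all } u\in\D^N.$$
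Such a plan is said to be adapted to $y$.

A $\mathcal P$-chain with $K$ terms is a sequence $\sum_{k<K}S^{kN}f_k$, where each $f_k$ is an outcome of some plan in $\mathcal P$.
\end{dfn}

Plans can be concatenated. Cut $u\in\D^{KN}$ into consecutive blocks $u^{(0)},\dots,u^{(K-1)}\in\D^N$, and choose $N$-plans $\Phi_k$, where the choice of $\Phi_k$ may depend on the blocks preceding $u^{(k)}$. Then
$$u\mapsto\sum_{k<K}S^{kN}\Phi_k(u^{(k)})$$
is a $KN$-plan.

The next lemma is the heart of the proof. At an arbitrarily small cost it imposes a new balancing condition, and it keeps completeness.

\begin{lem}\label{step}
Let $\mathcal P$ be a complete family of $N$-plans with uniformly bounded outcomes, let $q$ be a multiple of $N$ and let $\varepsilon>0$. Let $V$ be a linear space of sequences supported in $[0,3q)$ which contains all $\mathcal P$-chains with $q/N$ terms.

There are an integer $m\ge2$ and a complete family $\mathcal P'$ of $mq$-plans such that every outcome of a plan in $\mathcal P'$ is $q$-balanced and has the form
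\begin{equation}\label{form}
h+\sum_{i<2m}S^{iq}g_i,\qquad g_i\in V,\quad\|g_i\|_1\le\varepsilon,
\end{equation}
where $h$ is a $\mathcal P$-chain with $mq/N$ terms.
\end{lem}

\begin{proof}
Let $\mathcal Q$ be the family of $q$-plans obtained by concatenating $q/N$ plans from $\mathcal P$. It is complete: given $y$, use on the $k$-th block a plan adapted to $\{y_{t+kN}\}_{t\ge0}$. The outcomes of $\mathcal Q$ lie in $V$, and their $l_2$-norms are bounded by some $R$. Put
$$C=(R^2+2R)^{1/2},\qquad\delta=\frac{\varepsilon}{3\sqrt{3q}},$$
and fix $m\ge2$ so large that
\begin{equation}\label{m}
\tfrac12R^2m^{1/2}+Cm^{3/4}\le\delta m.
\end{equation}
For each sequence $y$ we construct an $mq$-plan adapted to $y$. The family $\mathcal P'$ will consist of these plans.

For $0\le i<2m$, let $y^i\in V$ be the vector such that $\langle y,S^{iq}g\rangle=\langle y^i,g\rangle$ for all $g\in V$. Let $\bar y$ be the mean of these $2m$ vectors, and put $x^i=y^i-\bar y$. If all $x^i$ vanish, we say that $y$ is degenerate. Otherwise we multiply $y$ by a positive number so that
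$$\sum_{i<2m}\|x^i\|_2=m.$$

Cut the input into $m$ blocks of length $q$, and set $F_0=0$. On the $i$-th block, $0\le i<m$, use a plan from $\mathcal Q$ adapted to $x^i+m^{-1/2}F_i$. Denote its outcome by $f_i$ and set $F_{i+1}=F_i+f_i$. Thus
$$\langle x^i,f_i\rangle\le-m^{-1/2}\langle F_i,f_i\rangle.$$
Write $F=F_m$. Since $2\sum_{i<m}\langle F_i,f_i\rangle=\|F\|_2^2-\sum_{i<m}\|f_i\|_2^2$, summation gives
\begin{equation}\label{potential}
\sum_{i<m}\langle x^i,f_i\rangle+\frac{\|F\|_2^2}{2m^{1/2}}\le\tfrac12R^2m^{1/2}.
\end{equation}
The first sum has modulus at most $mR$. Hence $\|F\|_2^2\le R^2m+2Rm^{3/2}$, and so
\begin{equation}\label{F}
\|F\|_2\le Cm^{3/4}.
\end{equation}

Let $e^i=x^i/\|x^i\|_2$, with $e^i=0$ if $x^i=0$. Let $\bar e$ be the mean of $e^0,\dots,e^{2m-1}$. Define
$$g_i=\begin{cases}-\delta(e^i-\bar e),&0\le i<m,\\-\delta(e^i-\bar e)-F/m,&m\le i<2m.\end{cases}$$
By~\eqref{m} and~\eqref{F} we have $\|g_i\|_2\le3\delta$, and therefore $\|g_i\|_1\le\varepsilon$. The outcome of our plan is, by definition,
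$$f=\sum_{i<m}S^{iq}f_i+\sum_{i<2m}S^{iq}g_i.$$
It has the form~\eqref{form} and is supported in $[0,(2m+2)q)\subset[0,3mq)$. The rule is causal, because $g_i$ does not depend on the input for $i<m$, while for $i\ge m$ the sequence $S^{iq}g_i$ vanishes on $[0,mq)$.

By construction,
\begin{equation}\label{zero}
\sum_{i<m}f_i+\sum_{i<2m}g_i=0.
\end{equation}
A shift by a multiple of $q$ does not change the sums over residue classes modulo $q$, so $f$ is $q$-balanced. It also follows from~\eqref{zero} that the contribution of $\bar y$ to $\langle y,f\rangle$ cancels:
$$\langle y,f\rangle=\sum_{i<m}\langle x^i,f_i\rangle+\sum_{i<2m}\langle x^i,g_i\rangle.$$
If $y$ is degenerate, this is zero. Otherwise, since $\sum_{i<2m}x^i=0$, we have
$$\sum_{i<2m}\langle x^i,g_i\rangle=-\delta\sum_{i<2m}\|x^i\|_2-\frac1m\sum_{m\le i<2m}\langle x^i,F\rangle\le-\delta m+\|F\|_2.$$
Combining this with~\eqref{potential}, \eqref{F} and~\eqref{m}, we obtain $\langle y,f\rangle\le0$.
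\end{proof}

\begin{proof}[Proof of Theorem~\ref{causal}]
Let $N_0=1$, and let $\mathcal P_0$ consist of the $1$-plans $u_0\mapsto(u_0+e,0,0,\dots)$ with $e\in\D$. This family is complete: take $e=-y_0/|y_0|$ if $y_0\ne0$. Every $\mathcal P_0$-chain is bounded by $2$.

Suppose that $N_{j-1}$ and a complete family $\mathcal P_{j-1}$ of $N_{j-1}$-plans have been constructed. Apply Lemma~\ref{step} with $q=q_j$ and $\varepsilon=2^{-j}/6$. For $V$ take all sequences supported in $[0,3q_j)$ if $j=1$, and all $q_{j-1}$-balanced ones if $j\ge2$. This defines $N_j=mq_j$ and a complete family $\mathcal P_j$ of $N_j$-plans with uniformly bounded, $q_j$-balanced outcomes. Both depend only on $q_1,\dots,q_j$.

By~\eqref{form}, a $\mathcal P_j$-chain is the sum of a $\mathcal P_{j-1}$-chain and a remainder $r$. The remainder is a sum of sequences of $l_1$-norm at most $2^{-j}/6$, supported in intervals $[iq_j,(i+3)q_j)$, and each $i$ occurs at most twice. For $j\ge2$ these sequences are $q_{j-1}$-balanced. Lemma~\ref{overlap} gives
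\begin{equation}\label{rem}
\|r\|_\infty\le2^{-j},\qquad\|\Sigma_{q_l}r\|_\infty\le2^{-j}\quad(1\le l<j).
\end{equation}
Hence every $\mathcal P_j$-chain is bounded by $3$. In particular, the outcomes of $\mathcal P_l$ have $l_1$-norm at most $9N_l$. For $l\ge1$ they are $q_l$-balanced, so Lemma~\ref{overlap} shows that $\|\Sigma_{q_l}f\|_\infty\le27N_l$ for every $\mathcal P_l$-chain $f$. Using~\eqref{rem} again, we obtain
\begin{equation}\label{chain}
\|\Sigma_{q_l}f\|_\infty\le28N_l\quad\text{for every $\mathcal P_j$-chain } f,\ j\ge l\ge1.
\end{equation}

Fix a plan $\Phi_j\in\mathcal P_j$ for each $j\ge1$. Put $T_1=0$ and $T_{j+1}=T_j+N_j$. Let $u^{(j)}\in\D^{N_j}$ be the block of $u$ on $[T_j,T_{j+1})$, and define
$$v=\sum_{j\ge1}S^{T_j}\Phi_j(u^{(j)}).$$
This map is causal. The $j$-th term is supported in $I_j=[T_j,T_j+3N_j)$. Since $N_{j+1}\ge2N_j$, every $t$ lies in at most two of these intervals. Thus $\|v\|_\infty\le6$.

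Fix $l\ge1$. For $j\ge l$ the $j$-th term is $q_l$-balanced, so its image under $\Sigma_{q_l}$ is supported in $I_j$. By~\eqref{chain}, these terms together contribute at most $56N_l$ to $\|\Sigma_{q_l}v\|_\infty$. The terms with $j<l$ have total $l_1$-norm at most $9\sum_{j<l}N_j\le9N_l$. Hence $\|\Sigma_{q_l}v\|_\infty\le65N_l$.
\end{proof}

\section{Orbits of plane motions}\label{orbits}

Let $\Lambda=\{a\in\mathbb Z[i]:|a|\le15\}$. Given $\lambda$ with $|\lambda|=1$, consider the rigid motions
$$\gamma_a(z)=\lambda z+a,\quad a\in\Lambda.$$
The aim of this section is the following statement.

\begin{prop}\label{attractor}
There are a transcendental number $\lambda$ with $|\lambda|=1$, a non-empty compact set $Y\subset7\D$ and compact sets $W_0=8\D,W_1,W_2,\dots$ such that

(i) for every $t\ge0$ and $z\in W_t$ there are at least two $a\in\Lambda$ with $\gamma_a(z)\in W_{t+1}$;

(ii) $\sup_{z\in W_t}{\rm dist}(z,Y)\to0$ as $t\to\infty$;

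(iii) the set $Y$ and the difference sets $\alpha Y-\beta Y$, $|\alpha|=|\beta|=1$, have Hausdorff dimension zero.
\end{prop}

We begin with the choice of parameters. In the notation of Theorem~\ref{causal}, put
$$n_j=(265N_j)^{2q_j}.$$

\begin{lem}\label{lambda}
The moduli $q_j$ in Theorem~\ref{causal} can be chosen so that the number $\lambda=\exp(2\pi i\sum_j1/q_j)$ is transcendental and
$$\delta_j:=66N_j|\lambda^{q_j}-1|\le n_j^{-j}\quad\text{for all } j\ge1.$$
\end{lem}

\begin{proof}
Enumerate the algebraic numbers of modulus one as $\alpha_1,\alpha_2,\dots$, and write $\lambda_j=\exp(2\pi i\sum_{l\le j}1/q_l)$. Choose $q_1\ge2$ with $\lambda_1\ne\alpha_1$. Given $q_1,\dots,q_j$, the numbers $N_j$ and $n_j$ are determined. Choose a multiple $q_{j+1}$ of $N_j$ so large that
$$\frac{4\pi}{q_{j+1}}<|\lambda_j-\alpha_j|,\qquad66N_jq_j\frac{4\pi}{q_{j+1}}\le n_j^{-j},$$
and such that $\lambda_{j+1}\ne\alpha_{j+1}$. The last condition excludes at most one value of $q_{j+1}$.

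Since $q_{l+1}\ge2q_l$, we have $|\lambda-\lambda_j|\le4\pi/q_{j+1}$. Hence $\lambda\ne\alpha_j$ for all $j$. Since $\lambda_j^{q_j}=1$, we also have $|\lambda^{q_j}-1|\le4\pi q_j/q_{j+1}$.
\end{proof}

Fix these $q_j$ and $\lambda$. Define the finite sets
$$G_j=\Big\{\sum_{k<q_j}\lambda^ks_k:\ s_k\in\mathbb Z[i],\ |s_k|\le132N_j\Big\}.$$
The set $G_j$ has at most $n_j$ elements. Define also the finitely supported sequences
$$b_j=\frac1{\lambda^{q_j}-1}(\lambda,\lambda^2,\dots,\lambda^{q_j},0,0,\dots).$$

The next lemma converts a bound for partial sums into closeness to $G_j$.

\begin{lem}\label{near}
Let $z\in\mathbb C$, put $z_{-1}=z$, and let $\mathbf z=\{z_t\}_{t\ge0}$ satisfy $z_t-\lambda z_{t-1}\in\mathbb Z[i]$ for all $t\ge0$. Put $p=\Sigma_{q_j}(zb_j+\mathbf z)$. If $t\ge q_j$ and $|p_s|\le66N_j$ for $t-q_j\le s\le t$, then
$${\rm dist}(z_t,G_j)\le\delta_j.$$
\end{lem}

\begin{proof}
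Write $q=q_j$, $a_t=z_t-\lambda z_{t-1}$ and $e_0=(1,0,0,\dots)$. We have
$$(1-\lambda S)\mathbf z=a+\lambda ze_0,\qquad(1-\lambda S)b_j=\frac{\lambda e_0-\lambda^{q+1}S^qe_0}{\lambda^q-1}.$$
Therefore
$$(1-\lambda S)(zb_j+\mathbf z)=a+c(1-S^q)e_0,\qquad c=\frac{z\lambda^{q+1}}{\lambda^q-1}.$$
Applying $\Sigma_q$, we get $(1-\lambda S)p=\Sigma_qa+ce_0$. Hence $p_s-\lambda p_{s-1}\in\mathbb Z[i]$ for all $s\ge1$. Since $b_j$ vanishes on $[q,\infty)$,
$$z_t=p_t-p_{t-q}=(\lambda^q-1)p_{t-q}+\sum_{k<q}\lambda^k(p_{t-k}-\lambda p_{t-k-1}).$$
The first term on the right has modulus at most $\delta_j$, and the sum belongs to $G_j$.
\end{proof}

The sequences $b_j$ are very large. They record the initial point, and we remove their effect by a slow drift.

\begin{lem}\label{drift}
There is a sequence $\sigma$ with $\|\sigma\|_\infty\le1/8$ such that, for every $j\ge1$,
$$|(\Sigma_{q_j}(b_j+\sigma))_t|\le1/8\quad\text{for all sufficiently large } t.$$
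\end{lem}

\begin{proof}
For $0\le r<q_j$, the sum of the terms of $b_{j+1}$ over the class $r$ modulo $q_j$ equals
$$\frac{\lambda^{r+1}}{\lambda^{q_{j+1}}-1}\sum_{k<q_{j+1}/q_j}\lambda^{kq_j}=\frac{\lambda^{r+1}}{\lambda^{q_j}-1}.$$
Hence $b_{j+1}-b_j$ is $q_j$-balanced.

We define finitely supported sequences $\sigma^{(j)}$ inductively, so that
\begin{equation}\label{bal}
b_j+\sigma^{(1)}+\dots+\sigma^{(j)}\quad\text{is $q_j$-balanced}.
\end{equation}
Let $d_j$ be the sequence supported in $[0,q_j)$ which has the same sums over the classes modulo $q_j$ as $b_j+\sigma^{(1)}+\dots+\sigma^{(j-1)}$. For $j\ge2$ it is $q_{j-1}$-balanced, by the previous paragraph and the induction hypothesis. Choose an integer $K_j\ge1$ with $\|d_j\|_1/K_j\le2^{-j}/8$, and set
$$\sigma^{(j)}=-\frac1{K_j}\sum_{k<K_j}S^{kq_j}d_j.$$
Then~\eqref{bal} holds. By Lemma~\ref{overlap},
$$\|\sigma^{(j)}\|_\infty\le2^{-j}/8,\qquad\|\Sigma_{q_l}\sigma^{(j)}\|_\infty\le2^{-j}/8\quad(l<j).$$
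Put $\sigma=\sum_j\sigma^{(j)}$. The image of the sequence~\eqref{bal} under $\Sigma_{q_j}$ is finitely supported, and the remaining terms of $\sigma$ contribute at most $1/8$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{attractor}]
Write the causal map of Theorem~\ref{causal} as
$$v_t=u_t+c_t(u_0,\dots,u_{t-1}).$$
Let $z=z_{-1}\in8\D$. Call a finite or infinite sequence $z_0,z_1,\dots$ a \emph{play} from $z$ if, for each of its indices $t$,
$$z_t\in\lambda z_{t-1}+\mathbb Z[i]\quad\text{and}\quad u_t:=z_t-z\sigma_t-c_t(u_0,\dots,u_{t-1})\in\D.$$
Thus $z_t$ may be any point of a translate of $\mathbb Z[i]$ lying in a closed unit disc, and both the translate and the disc are determined by the past.

Every closed unit disc contains at least two points of $\mathbb Z[i]$. Indeed, by symmetry we may assume that its centre is $x+iy$ with $0\le y\le x\le1/2$, and then it contains $0$ and $1$. So every finite play, including the empty one, can be continued in at least two ways.

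Along an infinite play we have $\mathbf z=z\sigma+v$. Hence $|z_t|\le7$ for $t\ge0$, and so $z_t-\lambda z_{t-1}\in\Lambda$. Moreover,
$$\Sigma_{q_j}(zb_j+\mathbf z)=z\,\Sigma_{q_j}(b_j+\sigma)+\Sigma_{q_j}v.$$
By Lemma~\ref{drift} and Theorem~\ref{causal}, the terms of this sequence have modulus at most $1+65N_j\le66N_j$ from some index on. This index does not depend on $z$ or on the play. By Lemma~\ref{near} there are numbers $t_j\ge0$ such that, in every play,
\begin{equation}\label{trap}
z_t\in7\D\cap(G_j+\delta_j\D)\quad\text{for } t\ge t_j.
\end{equation}

For $t\ge0$, let $W_t$ be the closure of the set of all values $z_{t-1}$ in all plays from all points of $8\D$. In particular, $W_0=8\D$. Each such value $z$ satisfies $\gamma_a(z)\in W_{t+1}$ for two different $a\in\Lambda$. There are only finitely many pairs of elements of $\Lambda$, so this property passes to the closure. This proves (i).

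Put
$$Y_J=7\D\cap\bigcap_{j\le J}(G_j+\delta_j\D),\qquad Y=\bigcap_JY_J.$$
By~\eqref{trap}, for each $J$ we have $W_t\subset Y_J$ for all large $t$. So the sets $Y_J$ form a decreasing sequence of non-empty compact sets. Therefore $Y\neq\emptyset$ and $\sup_{z\in Y_J}{\rm dist}(z,Y)\to0$. This proves (ii).

Finally, each of the sets in (iii) is covered, for every $j$, by at most $n_j^2$ discs of radius $2n_j^{-j}$. Since $n_j^2(2n_j^{-j})^s\to0$ for every $s>0$, assertion (iii) follows.
\end{proof}

\section{A compact paradoxical set}\label{set}

We keep $\lambda$, $Y$ and $W_t$ from Proposition~\ref{attractor}. For a word $w=a_1\dots a_t$ of length $t\ge0$ in the alphabet $\Lambda$, put $\gamma_w=\gamma_{a_t}\circ\dots\circ\gamma_{a_1}$. Then
$$\gamma_w(z)=\lambda^tz+c_w,\qquad c_w=\sum_{s=1}^ta_s\lambda^{t-s}.$$
Since $\lambda$ is transcendental, $c_w\ne c_{w'}$ for different words of the same length.

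\begin{lem}\label{generic}
There is a set $X_0=\rho Y+\xi$, with $|\rho|=1$ and $|\xi|<1$, such that the set $Y$ and the sets $\gamma_wX_0$, where $w$ runs over all words, are pairwise disjoint.
\end{lem}

\begin{proof}
Let $w\ne w'$ have the same length $t$. If $\gamma_wX_0$ meets $\gamma_{w'}X_0$, then
$$\rho^{-1}\lambda^{-t}(c_w-c_{w'})\in Y-Y.$$
As $\rho$ varies, the left-hand side runs over a circle of positive radius. By Proposition~\ref{attractor}(iii), the inclusion holds only for a set of $\rho$ of length zero. Fix $\rho$ outside the union of these countably many sets.

Now let $w$ and $w'$ have lengths $t\ne t'$. If $\gamma_wX_0$ meets $\gamma_{w'}X_0$, then
$$(\lambda^t-\lambda^{t'})\xi\in\rho\lambda^{t'}Y-\rho\lambda^tY+c_{w'}-c_w.$$
Similarly, if $\gamma_wX_0$ meets $Y$, then $\lambda^t\xi\in Y-\rho\lambda^tY-c_w$. Each of these countably many conditions confines $\xi$ to a set of area zero. Choose $\xi$ with $|\xi|<1$ outside their union.
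\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have $X_0\subset8\D=W_0$. Define
$$X_{t+1}=W_{t+1}\cap\bigcup_{a\in\Lambda}\gamma_aX_t,\qquad U=\bigcup_{t\ge0}X_t,\qquad X=U\cup Y.$$
Each $X_t$ is a compact subset of $W_t$. By Proposition~\ref{attractor}(ii), the set $X$ is compact. Since $U\subset\bigcup_w\gamma_wX_0$, the set $X$ is covered by countably many congruent copies of $Y$, and so it has Hausdorff dimension zero. By Lemma~\ref{generic}, $U=X\setminus Y$.

For $a\in\Lambda$ put
$$P_a=U\cap\gamma_a^{-1}U.$$
These sets have two properties.
\begin{enumerate}
\item[(P1)] Every point of $U$ belongs to at least two of the sets $P_a$.
\item[(P2)] The sets $X_0$ and $\gamma_aP_a$, $a\in\Lambda$, are pairwise disjoint subsets of $U$.
\end{enumerate}
Property (P1) follows from Proposition~\ref{attractor}(i) and the definition of $X_{t+1}$. Property (P2) follows from Lemma~\ref{generic}, because $\gamma_aP_a$ lies in the union of the sets $\gamma_wX_0$ over the words $w$ ending in $a$.

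We first prove (ii). Write $P_a=C_a\setminus C_a'$, where
$$C_a=X\cap\gamma_a^{-1}X,\qquad C_a'=C_a\cap(Y\cup\gamma_a^{-1}Y).$$
The sets $C_a$, $C_a'$ and their images under $\gamma_a$ are compact subsets of $X$. Hence $m(\gamma_aP_a)=m(P_a)$. Also $m(X_0)=m(Y)$. By (P1) and (P2),
$$m(Y)+2m(U)\le m(X_0)+\sum_{a\in\Lambda}m(\gamma_aP_a)\le m(U).$$
Thus $m(X)=m(Y)+m(U)=0$.

We turn to (i). Call a map a \emph{piecewise motion} if its domain splits into finitely many Borel sets, on each of which it agrees with an orientation preserving rigid motion. Order $\Lambda$. For $x\in U$, let $a$ and $a'$ be the first two letters with $x\in P_a$ and $x\in P_{a'}$, and put
$$\phi_0(x)=\gamma_a(x),\qquad\phi_1(x)=\gamma_{a'}(x).$$
By (P2), these are injective piecewise motions from $U$ to $U\setminus X_0$ with disjoint ranges. Define $\psi:X\to U$ by $\psi=\phi_0$ on $U$ and $\psi(y)=\rho y+\xi$ on $Y$. It is injective. So
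\begin{equation}\label{theta}
\theta_0=\phi_0\circ\psi,\qquad\theta_1=\phi_1\circ\psi
\end{equation}
are injective piecewise motions from $X$ to $X$ with disjoint ranges.

It remains to apply the Schr\"oder--Bernstein construction. Put
$$B=\bigcup_{n\ge0}\theta_0^n\big(X\setminus(\theta_0X\cup\theta_1X)\big).$$
This is a Borel set. It is disjoint from $\theta_1X$, and
$$B=\big(X\setminus(\theta_0X\cup\theta_1X)\big)\sqcup\theta_0B.$$
Let $\theta$ be the identity on $B$ and be equal to $\theta_0$ on $X\setminus B$. Then $\theta$ is an injective piecewise motion, and its range is
$$B\sqcup(\theta_0X\setminus\theta_0B)=X\setminus\theta_1X.$$
Thus $X=\theta X\sqcup\theta_1X$. The pieces of $\theta^{-1}$ and $\theta_1^{-1}$, with the corresponding motions, give the required decomposition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dimension}]
For $d\ge2$ use the set $X\subset\mathbb R^2\subset\mathbb R^d$. For $d=1$, every isometry between subsets of $\mathbb R$ extends to an isometry of $\mathbb R$. The isometry group of $\mathbb R$ has an abelian subgroup of index two, so Theorem~\ref{supra} applies.
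\end{proof}

\begin{proof}[Proof of Theorem~\ref{partb}]
Take $X$, $A_i$, $g_i$, $k$ and $l$ from Theorem~\ref{main}(i). Let $E=X\times\{0,\dots,2k-1\}$. Use the Euclidean distance within each copy of $X$, and declare points of different copies to be at distance ${\rm diam}\,X$. Then $E$ is a compact metric space.

For an injective map $c:\{1,\dots,k\}\to\{0,\dots,2k-1\}$, put
$$A(c)=\bigcup_{i=1}^kA_i\times\{c(i)\},\qquad A'(c)=\bigcup_{i=1}^kg_iA_i\times\{c(i)\}.$$
All these Borel sets are congruent to each other. Let $A$ be one of them.

For $0\le r<2k$, let $c_r(i)$ be the residue of $r+i$ modulo $2k$. Each copy of $X$ receives each piece $A_i$ from exactly one of the sets $A(c_r)$. So these $2k$ sets partition $E$.

For $0\le r<k$, let $c'_r(i)$ be the residue of $r+i$ modulo $k$ if $i\le l$, and this residue plus $k$ if $i>l$. From the sets $A'(c'_r)$, each of the first $k$ copies of $X$ receives each piece $g_iA_i$ with $i\le l$ exactly once. Each of the last $k$ copies receives each piece $g_iA_i$ with $i>l$ exactly once. So these $k$ sets partition $E$.
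\end{proof}

\begin{rem}
The rotation $\lambda$ is extremely well approximated by roots of unity, and this is used in an essential way. We do not know whether Theorem~\ref{main}(i) can hold with motions of the plane having algebraic coefficients. Nor do we know whether the space in Theorem~\ref{partb} can be a subset of some $\mathbb R^d$.
\end{rem}

\section{Application to singular traces}\label{appl}

We now determine how much invariance the integral~\eqref{integral} can have on a general compact metric space.

\begin{dfn}
Let $X$ be a compact metric space. A linear functional $\ell$ on $\mathcal B(X)$ is congruence invariant if
$$\ell(f\circ g^{-1})=\ell(f)$$
for every isometry $g:V\to V'$ between Borel subsets of $X$ and every $f\in\mathcal B(X)$ vanishing off $V$. Here $f\circ g^{-1}$ is extended by zero off $V'$.
\end{dfn}

Part (i) of the next theorem is Mycielski's theorem~\cite{M}, written in terms of traces by means of Theorem~\ref{bijection}. We include the short proof for comparison. Part (ii) assumes neither positivity nor continuity.

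\begin{thm}\label{traces}
(i) For every non-empty compact metric space $X$ there are a representation $\pi$ of $\mathcal B(X)$ and an operator $0\le A\in\Li$ with the following property. For every positive normalised trace $\tau$, the formula
$$\int_Xf\,dm_\tau=\tau(\pi(f)A),\quad f\in C(X),$$
defines a Borel probability measure $m_\tau$ which takes equal values on congruent open sets.

(ii) Let $X$ be the set from Theorem~\ref{main}. Every congruence invariant linear functional on $\mathcal B(X)$ is zero. In particular, let $\tau$ be a trace on any ideal of operators on $H$, let $A$ belong to this ideal and let $\pi$ be any representation of $\mathcal B(X)$ on $H$. If the functional $f\mapsto\tau(\pi(f)A)$ is congruence invariant, then it vanishes identically.
\end{thm}

\begin{proof}
(i) For $n\ge0$, let $\Gamma_n\subset X$ have the largest cardinality among the sets whose distinct points are at distance at least $2^{-n}$. Let $\nu_n$ be the uniform probability measure on $\Gamma_n$. Put
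$$H=\bigoplus_{n\ge0}L_2(\nu_n)\otimes\mathbb C^{2^n},$$
and let $\pi(f)$ act by multiplication on the first factors. Let $J:H\to H$ be the isometry which maps the fixed orthonormal basis, in order, to the vectors $1\otimes e_k$, $1\le k\le2^n$, $n=0,1,\dots$ Here $e_k$ is the standard basis of $\mathbb C^{2^n}$. Put $A=J\,{\rm diag}(D\mathbf 1)J^*$.

Let $B$ be the Banach limit corresponding to $\tau$ by Theorem~\ref{bijection}, and let $x_n=\int f\,d\nu_n$. Then
$$\tau(\pi(f)A)=\tau\big(J^*\pi(f)J\,{\rm diag}(D\mathbf 1)\big)=\tau({\rm diag}(Dx))=B(x).$$
So $m=m_\tau$ is a well defined probability measure.

Let $O\subset X$ be open, let $g:O\to X$ be isometric and let $K\subset O$ be compact. Choose a compact set $K'\subset O$ and $f\in C(X)$ with $\chi_K\le f\le\chi_{K'}$. Let $L_\delta$ be the closed $\delta$-neighbourhood of $gK'$. If $2^{-n}<\delta$, then the sets $g(\Gamma_n\cap K')$ and $\Gamma_n\setminus L_\delta$ are disjoint, and distinct points of their union are at distance at least $2^{-n}$. The maximality of $\Gamma_n$ gives
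$$\nu_n(K')\le\nu_n(L_\delta).$$
Choose $f'\in C(X)$ with $\chi_{L_\delta}\le f'\le\chi_{L_{2\delta}}$. A Banach limit is positive and vanishes on finitely supported sequences. Therefore
$$m(K)\le\int f\,dm\le\int f'\,dm\le m(L_{2\delta}).$$
Letting $\delta\to0$, we get $m(K)\le m(gK')\le m(gO)$. Hence $m(O)\le m(gO)$. If $gO$ is open, the reverse inequality follows by symmetry.

(ii) Let $\theta_0$ and $\theta_1$ be the piecewise motions~\eqref{theta}. Define an operator on the Banach space $\mathcal B(X)$ by
$$\Theta f=\tfrac12\big(f\circ\theta_0^{-1}+f\circ\theta_1^{-1}\big),$$
where both terms are extended by zero. Their supports are disjoint, so $\|\Theta\|=1/2$ and $1-\Theta$ is invertible. If $\ell$ is congruence invariant, then splitting $f$ according to the pieces of $\theta_0$ and $\theta_1$ shows that $\ell\circ\Theta=\ell$. Thus $\ell$ vanishes on $(1-\Theta)\mathcal B(X)=\mathcal B(X)$.
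\end{proof}

\end{document}
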